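\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist,titlesec}
\titlelabel{\thetitle. }
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PS}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\nF}[1]{\|#1\|_F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}

\title{Distracted in Every Direction:\\
Nearest Neighbor Search under Low-Rank Corruption}
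\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nearest neighbor search among matrices, when the query may differ from its match by a corruption of rank $k$ whose direction is unknown and whose magnitude is arbitrary. For diagonal matrices this is the robust nearest neighbor problem of Har-Peled and Mahabadi. In general there are no coordinates to sample, and we prove that data-independent hashing fails.

For the distance $\rank(A-Q)$, we show that the threshold of approximability is exactly $2$. For all constants $c>2$ and $\delta>0$, there is a $c$-approximate data structure for $n$ matrices with preprocessing time $n^{1+2/c+\delta}$ and query time $n^{2/c+\delta}$, up to factors polynomial in the size of one matrix and in $\log n$. With larger polynomial space, the query time is polylogarithmic in $n$. For $c<2$, polynomial preprocessing and truly sublinear queries would refute the Strong Exponential Time Hypothesis.

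We also handle noise. If some point is at Frobenius distance $r$ from the query after the top $k$ singular values of the difference are discarded, we find one at distance $O(r/\sqrt\delta)$ after $O(k/\delta)$ are discarded, with overhead $n^{\delta}$. The main tool is an efficiently computable embedding of the real rank distance into squared Euclidean distance, with average distortion $2+\eps$ in every dimension.
\end{abstract}

\section{Introduction}

In the \emph{approximate nearest neighbor} (ANN) problem one preprocesses $n$ points, so that a point nearly closest to a query can be found without reading them all. In high dimensions the standard tool is locality sensitive hashing (LSH) \cite{IM98}. The usual distances are fragile, however, as one faulty coordinate can make a perfect match look far away.

Har-Peled and Mahabadi \cite{HM17} addressed this by discarding the $k$ worst coordinates of the difference between two points. Suppose that the best Euclidean distance in this sense is $r$. They showed that $O(n^\delta\log n)$ ordinary ANN queries find a point at distance $O(r/\sqrt\delta)$, after $O(k/\delta)$ coordinates are discarded. Their algorithm samples coordinates in the hope of missing the damaged ones, and they close by asking for an approach that is not tied to such sampling.

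Sampling requires knowing a basis in which the damage is sparse, and often no such basis is known. Consider a change of lighting added to every frame of a video, a few hidden factors added to a covariance matrix, or a low-rank update to the weights of a network. Each can alter every entry of a matrix by an arbitrary amount, yet each has low rank.

In this paper the points are $m\times m$ matrices, and we discard the $k$ largest \emph{singular values} of the difference. The distance between a point $A$ and the query $Q$ is
\[
 \tail_k(A-Q)=\min\{\nF{A-Q-E} : \rank E\le k\}.
\]
On diagonal matrices this is exactly the Euclidean problem of \cite{HM17}.

\paragraph{The rank distance.}
Without noise, the task is to find the point minimizing $\rank(A-Q)$. This is the classical \emph{rank metric}. It contains the Hamming distance as its diagonal case. It also captures corruption by whole rows and columns, and matroid budgets on the set of ignored coordinates (Remark~\ref{rem:budget}).

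\subsection{Results}

Entries are $b$-bit integers, and $\tO(\cdot)$ hides factors polynomial in $m$, $b$ and $\log n$. All results hold for every value of $k$.

\smallskip
\begin{compactenum}[(A)]
\item \textsc{ANN under the rank distance.} For constants $c>2$ and $\delta>0$, we get a $c$-approximation with $\tO(n^{1+2/c+\delta})$ preprocessing time and space, and $\tO(n^{2/c+\delta})$ query time (Theorem~\ref{thm:rank}). Alternatively, a $(2+\eps)$-approximation is possible with $\tO(n^{O(1/\eps^2)})$ preprocessing and $\tO(1)$ query time (Appendix~\ref{app}).

\smallskip
\item \textsc{The factor two is optimal.} Under the Strong Exponential Time Hypothesis (SETH), no constant factor below $2$ is achievable with polynomial preprocessing and truly sublinear query time (Theorem~\ref{thm:seth}). In contrast, every constant factor above $1$ is achievable for the Hamming distance.

\smallskip
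\item \textsc{Noisy version.} If $r=\min_A\tail_k(A-Q)$, we return a point $A$ with $\tail_{O(k/\delta)}(A-Q)=O(r/\sqrt\delta)$, using $\tO(n^{1+\delta})$ preprocessing and $\tO(n^\delta)$ query time (Theorem~\ref{thm:noisy}). Thus the approximation guarantee of \cite{HM17} extends from sparse corruption to arbitrary low-rank corruption.

\smallskip
\item \textsc{Average embedding.} For any distribution on matrices, we compute a map into Euclidean space under which squared distances never exceed the rank distance. From \emph{every} query, they recover essentially half of it on average (Lemma~\ref{lem:embed}). Hence the real rank metric satisfies a dimension-free spectral gap inequality (Corollary~\ref{cor:gap}). This is false over $\mathbb F_2$.

\smallskip
\item \textsc{Looking at the data is necessary.} A data-independent hash family on integer matrices cannot distinguish rank $k$ from full rank with advantage more than $2^{-k}$ (Theorem~\ref{thm:oblivious}).
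\end{compactenum}

\subsection{Related Work}

We know of no earlier data structure with polynomial space, sublinear query time and a nontrivial approximation for either problem, for general $k$. For the Hamming distance, data-dependent hashing gives the query exponent $1/(2c-1)$ \cite{AR15}, and this is optimal in the hashing framework of \cite{AR16}. The exponent in (A) is within a factor of about four of this bound. Hardness under SETH is known for factors approaching $1$ in Hamming space \cite{Rub18}.

Much recent work goes beyond $\ell_1$ and $\ell_2$. It treats symmetric norms \cite{ANN17}, general norms \cite{ANN18}, Schatten norms \cite{ANN18,KNT21}, the earth mover's distance \cite{JWZ24} and the edit distance \cite{AN25}. The nuclear norm, handled in \cite{KNT21}, is the usual convex surrogate for rank \cite{CLMW11}. But no norm can serve here, since a corruption of rank one may have arbitrarily large norm.

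The route from nonlinear spectral gaps and average embeddings to ANN is due to Andoni, Naor, Nikolov, Razenshteyn and Waingarten \cite{ANN18} and to Kush, Nikolov and Tang \cite{KNT21}; see also \cite{Nao21,AN25}. We follow this route. Those reductions lose at least constant factors in the approximation, so reaching the threshold $2$ requires a new one.

\paragraph{Scaling.}
Spreading vectors or subspaces evenly by a linear map is a classical idea. It underlies Tyler's estimator and its Grassmannian version \cite{Tyl87,AMR05}, Forster's transform \cite{For02} and Brascamp--Lieb scaling \cite{GGOW18}. When no such map exists, the obstruction is a chain of subspaces, the Harder--Narasimhan filtration. Hirai and Sakabe \cite{HS24} study how gradient descent approaches obstructions of this kind. Comparing dimensions with Frobenius norms of projections appears in the work of Lubotzky and Zelmanov \cite{LZ08}. Our noisy embedding is centered at a barycenter for the S-divergence \cite{Sra16}.

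\subsection{Techniques}

\paragraph{Matrices as subspaces.}
After a standard sketch, the matrices are $t\times t$, with $t$ proportional to $k$. Identify $A$ with its graph $V_A=\{(u,Au)\}\subseteq\R^{2t}$. For an invertible $T$, let $P_A$ be the orthogonal projection onto $TV_A$. Then $\frac12\nF{P_A-P_Q}^2\le\rank(A-Q)$, whatever $T$ is. So near pairs stay near, and we are free to choose $T$ so as to spread the data.

\paragraph{Where the factor two comes from.}
Suppose that $T$ makes the average of $P_A$ over the data equal to $I/2$. Then, for every query, the average of $\frac12\nF{P_A-P_Q}^2$ is $t/2$, while no rank exceeds $t$.

Such a $T$ need not exist. We ask instead that the average projection be a prescribed, slowly decreasing function of $TT^\top$, and this can always be arranged approximately. Cutting the spectrum of this average at a random threshold gives a subspace that acts as a center. A scalar inequality then shows that the loss is still two.

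\paragraph{Noise.}
The map $T$ magnifies small differences enormously, and it would magnify noise as well. For the noisy version we thicken each subspace into an ellipsoid, which makes the embedding stable under noise for every $T$.

\paragraph{Hashing with feedback.}
A large average distance may be due to a few points, which a hash function quickly removes. We therefore hash in many weak steps, and after each one we recompute the embedding for the points that are still likely to survive. The steps are Gaussian filters \cite{BDGL16}, the reweighting resembles stochastic localization \cite{Eld13}, and filters are turned into a hash function by correlated sampling \cite{KT02}.

\section{Preliminaries}

\subsection{The problem}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\sigma_1\ge\sigma_2\ge\cdots$ for singular values. The data set $\PS$ consists of $n\ge 2$ matrices of size $m\times m$; rectangular matrices can be padded with zeros. Data and queries have $b$-bit integer entries. Success probabilities refer to a fixed query, and can be amplified by repetition.

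\begin{defn}
The \emph{truncated norm} of a matrix $\Delta$ is $\psi(\Delta)=\sum_i\min(\sigma_i(\Delta)^2,1)$.
\end{defn}

By the Eckart--Young theorem,
\begin{equation}\label{eq:psi}
 \psi(\Delta)=\min\{\rank E+\nF{D}^2:\ \Delta=E+D\},
\end{equation}
and the minimum is attained with $\|D\|\le1$. In particular, $\psi(\Delta)\le k+\tail_k(\Delta)^2$. Conversely, if $\psi(\Delta)\le j$ for an integer $j$, then $\tail_j(\Delta)\le\sqrt j$. Multiplying $\Delta$ by a matrix of norm at most $1$ does not increase $\psi$.

\begin{defn}
For $H\ge1$, a family of real $t\times t$ matrices is \emph{$H$-discrete} if each member has norm at most $H$, and each nonzero singular value of a difference of two members is at least $1/H$.
\end{defn}

The nonzero singular values of an integer matrix have product at least $1$, since the square of this product is a nonzero sum of squared minors. Hence the integer matrices of norm at most $R\ge1$ form a $(2R)^t$-discrete family.

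\subsection{Scaling}

Both of our embeddings are computed by the following iteration.

\begin{lemma}\label{lem:scale}
Let $\Psi$ be a differentiable concave function on positive definite $N\times N$ matrices. For invertible $T$, put $Y(T)=T\,\nabla\Psi(T^\top T)\,T^\top$, and assume that always $0\preceq Y(T)\preceq 2I$. Let $\Phi(G)=\Psi(G)-\ln\det G$. Then an invertible $T$ with $\nF{Y(T)-I}\le\zeta$ can be found with at most $1+4(\Phi(I)-\inf\Phi)/\zeta^2$ evaluations of $Y$, and $O(N^3)$ further operations per evaluation.
\end{lemma}

\begin{proof}
Start from $T=I$. Given $T$, let $Y=Y(T)$ and $X=(I-Y)/2$, so that $\|X\|\le1/2$. Replace $T$ by $CT$, where $C^\top C=I+X$. Then $G=T^\top T$ becomes $G+T^\top XT$.

By concavity, $\Psi$ increases by at most $\tr(XY)$. As $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$, the term $\ln\det G$ increases by at least $\tr X-\nF X^2$. So $\Phi$ changes by at most
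\[
 \tr(X(Y-I))+\nF X^2=-\nF{Y-I}^2/4 .
\]
This is less than $-\zeta^2/4$ as long as the goal has not been reached.
\end{proof}

\begin{remark}[Precision]
We count operations on real numbers. Each iteration multiplies $T$ by a matrix with singular values in $[1/2,2]$, and we run polynomially many iterations. All later arguments tolerate inverse polynomial errors in $Y$ and in the embedded points. So polynomially many bits of precision suffice.
\end{remark}

\section{From average distances to near neighbors}

\subsection{The preprocessing and query algorithms}

\paragraph{Input.}
In this section $\PS$ is a set of $n$ points of an arbitrary universe. A query $q$ determines a set $\PS_q\subseteq\PS$ of \emph{acceptable} answers.

\begin{defn}\label{def:scheme}
Let $a>1$, $\Lambda\ge1$ and $\gamma\in(0,1)$ be constants. A \emph{scheme} assigns to every distribution $\mu$ on $\PS$ a map $f_\mu$ from the universe to a Euclidean space, with $|f_\mu|^2\le\Lambda$. It \emph{serves} $q$ if there is a point $x^*\in\PS_q$ such that, for every $\mu$,
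\begin{compactenum}[\quad(i)]
\item $|f_\mu(q)-f_\mu(x^*)|^2\le1$, and
\item if $\mu(\PS_q)\le\gamma$, then $\E_{x\sim\mu}|f_\mu(q)-f_\mu(x)|^2\ge a$.
\end{compactenum}
The scheme has \emph{cost} $C_f$ if $f_\mu$ is built in time $C_f|\supp\mu|$, stored in space $C_f$ and evaluated in time $C_f$, and if acceptability is tested in time $C_f$.
\end{defn}

\begin{defn}
Let $w$ be nonnegative weights on $\PS$, not all zero. Let $\beta\in(0,1)$, let $\eta>0$, and let $s$ be a positive integer. A \emph{filter} is generated as follows. Put $\ell_0\equiv1$. For $i=1,\dots,s$, let $\mu_i$ be the distribution on $\PS$ proportional to $w\,\ell_{i-1}^\beta$, and let $f_i=f_{\mu_i}$. Draw a fresh standard Gaussian vector $g_i$, and for every $x$ in the universe set
\[
 \ell_i(x)=\ell_{i-1}(x)\exp\bigl(\eta\ip{g_i}{f_i(x)}-\eta^2|f_i(x)|^2/2\bigr).
\]
We write $\ell=\ell_s$, and call $\tau=s\eta^2$ the \emph{length} of the filter. With each $\mu_i$ we store $\lceil(\ln n)/\gamma\rceil$ independent samples from it, called \emph{witnesses}. The filter is \emph{blind} to $q$ if $\mu_i(\PS_q)\le\gamma$ for all $i$.
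\end{defn}

If a filter is not blind to $q$, then one of its witnesses is acceptable with probability at least $1-1/n$.

\paragraph{Preprocessing.}
Let $\xi\in(0,1)$ be a small constant and $\tau$ a large constant. Put $\beta=1/2$, $s=\lceil\Lambda\tau/\xi\rceil$, $\eta^2=\tau/s$, and
\[
 p_1=\tfrac18e^{-\tau/8-\sqrt\tau/2},\quad
 p_2=2e^{-(1-\xi)a\tau/8},\quad
 \Theta=\Bigl\lceil\frac{e^{\Lambda\tau}}{4p_1}\Bigr\rceil,\quad
 L=\Bigl\lceil\frac{\ln n}{\ln(1/p_2)}\Bigr\rceil .
\]
We build $\lceil4/p_1^L\rceil$ independent trees of depth $L$, each holding $\PS$ at its root. A node of depth less than $L$ that holds a set $S$ draws $2\Theta$ independent filters $\ell^{(j)}$, with $w=\one_S$. It also draws independent thresholds $U_j$, uniform in $[0,\Theta]$. Let $h(x)$ be the least $j$ with $\ell^{(j)}(x)\ge U_j$, and let $h(x)=\bot$ if there is none. The children of the node hold the nonempty sets $\{x\in S:h(x)=j\}$, for $j\ne\bot$.

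\paragraph{Query.}
In each tree, start at the root. Test all witnesses stored at the current node, and move to the child $h(q)$. If there is no such child, go on to the next tree. At depth $L$, scan the points of the leaf. Stop as soon as an acceptable point is seen.

\subsection{Analysis}

Fix a query $q$ served by the scheme.

\begin{lemma}\label{lem:filter}
Consider a filter of length $\tau$ with $\eta^2\Lambda\le\xi<1$, and let $\mathcal B$ be the event that it is blind to $q$. Then
\begin{compactenum}[\quad(a)]
\item $\E\ell(x)=1$ and $\E\,(\ell(x)-\Theta)_+\le e^{\Lambda\tau}/\Theta$, for every $x$ and every $\Theta>0$;
\item $\E\min(\ell(q),\ell(x^*))\ge e^{-\tau/8-\sqrt\tau/2}$;
\item $\E\bigl[\one_{\mathcal B}\sum_xw(x)\ell(x)^\beta\ell(q)^{1-\beta}\bigr]\le e^{-(1-\xi)\beta(1-\beta)a\tau/2}\sum_xw(x)$.
\end{compactenum}
\end{lemma}

\begin{proof}
Note that $\mu_i$ and $f_i$ are determined by $g_1,\dots,g_{i-1}$.

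(a) Given the past, the $i$th factor of $\ell(x)$ has mean $1$ and second moment $e^{\eta^2|f_i(x)|^2}$. So $\E\ell(x)=1$ and $\E\ell(x)^2\le e^{\Lambda\tau}$. Now use $(y-\Theta)_+\le y^2/\Theta$.

(b) Let $u_i=(f_i(q)+f_i(x^*))/2$ and $v_i=(f_i(q)-f_i(x^*))/2$. Change the probability measure by the density $\bar\ell=\prod_i\exp(\eta\ip{g_i}{u_i}-\eta^2|u_i|^2/2)$. Under the new measure, the vectors $\bar g_i=g_i-\eta u_i$ are independent standard Gaussians. Put $W=\eta\sum_i\ip{\bar g_i}{v_i}$ and $V=\eta^2\sum_i|v_i|^2$. By (i), $V\le\tau/4$. As $W$ is a sum of martingale differences, its second moment is at most $\tau/4$.

We have $\ell(q)=\bar\ell\,e^{W-V/2}$ and $\ell(x^*)=\bar\ell\,e^{-W-V/2}$. So the left side of (b) is the mean of $e^{-|W|-V/2}$ under the new measure, and Jensen's inequality gives the bound.

(c) Given the past, step $i$ multiplies $\ell(x)^\beta\ell(q)^{1-\beta}$ by a factor of mean $e^{-y_x}$, where
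\[
 y_x=\eta^2\beta(1-\beta)|f_i(x)-f_i(q)|^2/2\le\eta^2\Lambda/2\le\xi .
\]
Before this step, the terms of the sum are proportional to $\mu_i$. Thus the step multiplies the sum, in expectation, by $\E_{x\sim\mu_i}e^{-y_x}\le1-(1-\xi)\E_{x\sim\mu_i}y_x$. If $\mu_i(\PS_q)\le\gamma$, then by (ii) this is at most $e^{-(1-\xi)\beta(1-\beta)a\eta^2/2}$. Otherwise $\one_{\mathcal B}=0$. The claim follows by induction on $i$.
\end{proof}

\begin{lemma}\label{lem:node}
At a node holding $S$, we have $\Pr[h(q)=h(x^*)\ne\bot]\ge p_1$. Moreover, let $X=|\{x\in S:h(x)=h(q)\}|$ if $h(q)\neq\bot$ and the filter with index $h(q)$ is blind to $q$, and let $X=0$ otherwise. Then $\E X\le p_2|S|$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:filter}(a), $\E(\ell(q)-\Theta)_+\le4p_1\le1/2$. So a single filter passes $q$, meaning that $\ell(q)\ge U$, with probability at least $1/(2\Theta)$. It passes at least one of $q,x^*$ with probability between $1/(2\Theta)$ and $2/\Theta$. By Lemma~\ref{lem:filter}(b), it passes both with probability
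\[
 \E\min(\ell(q),\ell(x^*),\Theta)/\Theta\ge(8p_1-4p_1)/\Theta .
\]
With probability at least $1-1/e\ge1/2$, one of the $2\Theta$ filters passes $q$ or $x^*$. Given this, the first such filter passes both with probability at least $2p_1$. This proves the first claim.

For the second, $h(x)=h(q)=j$ requires that the earlier filters reject $q$, and that filter $j$ passes both points. Summing over $j$ and using Lemma~\ref{lem:filter}(c),
\[
 \E X\le2\Theta\cdot\E\Bigl[\one_{\mathcal B}\sum_{x\in S}\frac{\min(\ell(x),\ell(q))}{\Theta}\Bigr]
 \le2\E\Bigl[\one_{\mathcal B}\sum_{x\in S}\sqrt{\ell(x)\ell(q)}\Bigr]\le p_2|S|.\qedhere
\]
\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:hash}
Given a scheme with constants $a,\Lambda,\gamma$ and cost $C_f$, and a constant $\delta>0$, one can preprocess $\PS$ in time and space $O(C_f\,n^{1+1/a+\delta}\log^2n)$. A query takes time $O(C_f\,n^{1/a+\delta}\log^2n)$ and returns an acceptable point or fails. If the scheme serves the query, it succeeds with probability at least $0.9$.
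\end{theorem}

\begin{proof}
Choose $\xi$ small and then $\tau$ large, so that $p_2<1$ and $\ln(1/p_1)/\ln(1/p_2)\le1/a+\delta$. There are then $O(n^{1/a+\delta})$ trees. The sets on each level of a tree are disjoint, and each node builds $O(1)$ maps and draws $O(\log n)$ witnesses. This gives the preprocessing bound.

By Lemma~\ref{lem:node}, in each tree $x^*$ follows the path of $q$ to a leaf with probability at least $p_1^L$. This happens in some tree with probability at least $1-e^{-4}$, and then the search finds an acceptable point.

The path of $q$ in a tree does not depend on the witnesses. The expected size of its leaf, counted only when all filters selected along the path are blind, is at most $np_2^L\le1$. If one of these filters is not blind, the search reaches the leaf with probability at most $1/n$. So the expected number of points scanned per tree is at most $2$. We abort once the total exceeds $100$ times this bound on its expectation, which adds $0.01$ to the failure probability.
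\end{proof}

\section{ANN under the rank distance}

\subsection{The embedding}

Let $\mathcal A$ be an $H$-discrete family of $t\times t$ matrices. Let $\mu$ be a finitely supported distribution on $\mathcal A$, and let $\eps\in(0,1)$. Put $N=2t$ and
\[
 \nu=\sqrt{\frac{\eps}{8t}},\qquad K=\Bigl(\frac{4H(1+H)^2}{\nu}\Bigr)^2,\qquad
 J=\Bigl\lceil\frac{8Nt}{\eps}\Bigr\rceil,\qquad\zeta=\frac{\eps}{3\sqrt N}.
\]
For $\lambda>0$, define
\[
 \varphi(\lambda)=\frac1J\sum_{j=1}^J\frac1{1+K^j\lambda}.
\]
This function is decreasing and takes values in $(0,1)$. The sum for $\varphi(\lambda)-\varphi(K\lambda)$ telescopes, so
\begin{equation}\label{eq:slow}
 \varphi(\lambda)-\varphi(K\lambda)<1/J .
\end{equation}

Let $V_A=\{(u,Au):u\in\R^t\}\subseteq\R^N$. For an invertible $N\times N$ matrix $T$, let $P_A$ be the orthogonal projection onto $TV_A$. The embedding is $A\mapsto P_A$, where $T$ is chosen so that
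\begin{equation}\label{eq:fixed}
 \nF{\bar M-M}\le\zeta,\qquad\text{where }\ \bar M=\E_{A\sim\mu}P_A\ \text{ and }\ M=\varphi(TT^\top).
\end{equation}

\subsection{Analysis}

\subsubsection{Finding the scaling}

\begin{lemma}\label{lem:findT}
A matrix $T$ satisfying \eqref{eq:fixed} can be computed in time $|\supp\mu|\cdot\poly(t,\log H,1/\eps)$.
\end{lemma}

\begin{proof}
Let $B_A$ be an orthonormal basis of $V_A$, written as an $N\times t$ matrix. Apply Lemma~\ref{lem:scale} to the concave function
\[
 \Psi(G)=\E_{A\sim\mu}\ln\det(B_A^\top GB_A)+\frac1J\sum_{j=1}^J\ln\det(G+K^{-j}I).
\]
The first term contributes $\E\,TB_A(B_A^\top T^\top TB_A)^{-1}B_A^\top T^\top=\bar M$ to $Y(T)$. The second contributes $\frac1J\sum_jTT^\top(TT^\top+K^{-j}I)^{-1}=I-M$. Thus $Y=\bar M+I-M$ lies between $0$ and $2I$, and $Y-I=\bar M-M$.

We have $\Phi(I)\le N\ln2$. Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $G$. By interlacing, $\ln\det(B_A^\top GB_A)\ge\sum_i\min(\ln\lambda_i,0)$. The remaining terms of $\Phi$ sum to $\sum_i\frac1J\sum_j\ln(1+K^{-j}/\lambda_i)$, which is at least $\sum_i\max(0,\ln(K^{-J}/\lambda_i))$. So each eigenvalue contributes at least $-J\ln K$, and $\inf\Phi\ge-NJ\ln K$. The number of iterations is therefore $O(NJ\ln K/\zeta^2)$.
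\end{proof}

\subsubsection{A gap in the spectrum gives a center}

\begin{lemma}\label{lem:gap}
Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors of $TT^\top$ with eigenvalue at most $\lambda$, for some $\lambda>0$. Suppose that all other eigenvalues are at least $K\lambda$. Then, for all $A,Q\in\mathcal A$,
\begin{equation}\label{eq:center}
 \rank(A-Q)\le t+\tr\Pi-\tr(\Pi P_A)-\tr(\Pi P_Q)+2\nu^2t .
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be the image under $T^{-1}$ of the range of $\Pi$. It has dimension $\tr\Pi$, and is spanned by right singular vectors of $T$. Write $x=x^\parallel+x^\perp$ for the orthogonal decomposition along $F$. If $x=T^{-1}y$, then $x^\parallel=T^{-1}\Pi y$ and $x^\perp=T^{-1}(I-\Pi)y$.

The compression of $\Pi$ to $TV_A$ has $t$ eigenvalues in $[0,1]$, with sum $\tr(\Pi P_A)$. At least $\tr(\Pi P_A)-\nu^2t$ of them are at least $\nu^2$. Every $y$ in the span of the corresponding eigenvectors has $|\Pi y|\ge\nu|y|$. For $x=T^{-1}y$, this gives $|x^\parallel|\ge\nu|y|/\sqrt\lambda$ and $|x^\perp|\le|y|/\sqrt{K\lambda}$. Hence $V_A$ contains a subspace $U_A$, of dimension at least $\tr(\Pi P_A)-\nu^2t$, on which
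\[
 |x^\perp|\le\kappa|x^\parallel|,\qquad\text{where }\kappa=\frac1{\nu\sqrt K}=\frac1{4H(1+H)^2}.
\]
Define $U_Q$ in the same way.

The map $x\mapsto x^\parallel$ is injective on $U_A$ and on $U_Q$. Their images in $F$ intersect in a subspace $W$ with
\[
 \dim W\ge\tr(\Pi P_A)+\tr(\Pi P_Q)-2\nu^2t-\tr\Pi .
\]
Each $z\in W$ has unique preimages $x=(u,Au)\in U_A$ and $x'=(u',Qu')\in U_Q$, and $z\mapsto u$ is linear and injective. We have $|x-x'|\le2\kappa|z|\le2\kappa(1+H)|u|$, and so
\[
 |(A-Q)u|\le|Au-Qu'|+|Q(u'-u)|\le(1+H)|x-x'|\le\frac{|u|}{2H}.
\]
Thus $A-Q$ has at least $\dim W$ singular values smaller than $1/H$. Since $\mathcal A$ is $H$-discrete, they are zero, and $\rank(A-Q)\le t-\dim W$.
\end{proof}

\subsubsection{Rounding at a random threshold}

For $\theta\in[0,1]$, let $g(\theta)$ be the probability that $\theta$ exceeds a uniformly random number in $[1/4,3/4]$. That is, $g(\theta)$ is $2\theta-1/2$, clipped to $[0,1]$.

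\begin{lemma}\label{lem:scalar}
For all $\theta,y\in[0,1]$, we have $(1-2g(\theta))(\theta+y)+2g(\theta)\le2(\theta+y-2\theta y)$.
\end{lemma}

\begin{proof}
Subtract the left side from the right. For $\theta\in[1/4,3/4]$ the difference is $(2\theta-1)^2$. For $\theta<1/4$ it is $\theta+y(1-4\theta)$. For $\theta>3/4$ it is $(1-\theta)+(1-y)(4\theta-3)$. All three are nonnegative.
\end{proof}

\begin{lemma}\label{lem:embed}
For all $A,Q\in\mathcal A$ and every invertible $T$, we have $\frac12\nF{P_A-P_Q}^2\le\rank(A-Q)$. If $T$ satisfies \eqref{eq:fixed}, then for every $Q\in\mathcal A$,
\[
 \E_{A\sim\mu}\rank(A-Q)\le\E_{A\sim\mu}\nF{P_A-P_Q}^2+\eps .
\]
\end{lemma}

\begin{proof}
For the first claim,
\[
 \tfrac12\nF{P_A-P_Q}^2=t-\tr(P_AP_Q)\le t-\dim(V_A\cap V_Q)=\rank(A-Q).
\]

For the second, pick $z$ uniformly in $[1/4,3/4]$. Let $\Pi_z$ be the spectral projection of $M$ for its eigenvalues larger than $z$. Except with probability $2N/J$, no eigenvalue of $M$ lies in $[z-1/J,z]$. In that case \eqref{eq:slow} shows that Lemma~\ref{lem:gap} applies to $\Pi_z$, unless $\Pi_z=0$, when \eqref{eq:center} is trivial.

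For every $z$, the right side of \eqref{eq:center} equals $\frac12\nF{P_A-\Pi_z}^2+\frac12\nF{P_Q-\Pi_z}^2+2\nu^2t$, and so is nonnegative. Hence the exceptional values of $z$ cost at most $2Nt/J\le\eps/4$ on average. Also $2\nu^2t=\eps/4$. Let $\Gamma=\E_z\Pi_z=g(M)$. Averaging \eqref{eq:center} over $z$ and $A$, and using $\tr\bar M=\tr P_Q=t$, we get
\[
 \E_A\rank(A-Q)\le\tfrac12\tr\bigl((I-2\Gamma)(\bar M+P_Q)\bigr)+\tr\Gamma+\eps/2 .
\]

Replacing $\bar M$ by $M$ changes the right side by at most $\sqrt N\zeta/2$. In an eigenbasis of $M$, the matrix $\Gamma$ is diagonal, and the diagonal entries of $P_Q$ lie in $[0,1]$. Applying Lemma~\ref{lem:scalar} to each diagonal position gives
\[
 \tfrac12\tr\bigl((I-2\Gamma)(M+P_Q)\bigr)+\tr\Gamma\le\tr\bigl((I-2P_Q)M\bigr)+\tr P_Q .
\]
Replacing $M$ by $\bar M$ in the last expression changes it by at most $\sqrt N\zeta$, and turns it into $\E_A\nF{P_A-P_Q}^2$. The total error is at most $\eps/2+\frac32\sqrt N\zeta=\eps$.
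\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:rank}
Let $c>2$ and $\delta>0$ be constants. A set $\PS$ of $n$ matrices can be preprocessed in time and space $\tO(n^{1+2/c+\delta})$, with the following guarantee. Given a query $Q$, in time $\tO(n^{2/c+\delta})$ and with probability at least $2/3$, the data structure returns $A\in\PS$ with
\[
 \rank(A-Q)\le c\cdot\min_{A'\in\PS}\rank(A'-Q).
\]
\end{theorem}

\begin{proof}
Distance zero is handled by a dictionary. For each $k=1,\dots,m$ we build a structure in which $A$ is acceptable if $\rank(A-Q)\le ck$. We answer with the smallest $k$ that succeeds. It suffices to analyze the value of $k$ that equals the optimal distance, attained by $A^*$.

Let $t=\lfloor ck\rfloor+1$. Draw $t\times m$ matrices $S,S'$ with independent uniform entries in $\{1,\dots,200nt\}$, and put $\hat A=SAS'^\top$. This sketch does not increase ranks of differences. If $A$ is not acceptable, then $\det(\hat A-\hat Q)$ is a nonzero polynomial of degree $2t$ in the entries of $S,S'$. By the Schwartz--Zippel lemma, with probability at least $0.99$, we have $\rank(\hat A-\hat Q)=t>ck$ for all unacceptable $A$. Assume this holds.

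The sketches of all possible points and queries form an $H$-discrete family, with $\log H=\poly(m,b,\log n)$. Fix a small constant $\gamma>0$. Let $f_\mu(A)=P_{\hat A}/\sqrt{2k}$, where $T$ is given by Lemma~\ref{lem:findT} for the sketched distribution and $\eps=\gamma$. Then $|f_\mu|^2=t/(2k)\le(c+1)/2$, and the cost of this scheme is $\tO(1)$.

By Lemma~\ref{lem:embed}, condition (i) of Definition~\ref{def:scheme} holds for $A^*$, and condition (ii) holds with
\begin{equation}\label{eq:a}
 a=\bigl((1-\gamma)c-\gamma\bigr)/2 .
\end{equation}
Take $\gamma$ so small that $a>1$ and $1/a\le2/c+\delta/2$, and apply Theorem~\ref{thm:hash} with $\delta/2$.
\end{proof}

\begin{remark}[Other budgets]\label{rem:budget}
Theorem~\ref{thm:rank} covers the following two problems, in which points must agree exactly outside the ignored part.

First, let the points be vectors. Fix an integer matrix $U$, and let the cost of ignoring a set of coordinates be the rank of the corresponding columns of $U$. The map $x\mapsto U\operatorname{diag}(x)$ turns this distance into the rank distance.

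Second, let the distance between two matrices be the least number of rows and columns that cover all entries in which they differ. Multiply each entry by a random integer that depends only on its position. By K\"onig's theorem and the Schwartz--Zippel lemma, the distance becomes the rank distance with high probability.
\end{remark}

\begin{corollary}\label{cor:gap}
Let $(w_{ij})$ be a symmetric stochastic $n\times n$ matrix with second largest eigenvalue $\lambda_2<1$. For all real matrices $A_1,\dots,A_n$ of a common size,
\[
 \frac1{n^2}\sum_{i,j}\rank(A_i-A_j)\le\frac2{1-\lambda_2}\cdot\frac1n\sum_{i,j}w_{ij}\rank(A_i-A_j).
\]
\end{corollary}

\begin{proof}
A finite family is $H$-discrete for some $H$. Apply Lemma~\ref{lem:embed} to the uniform distribution. Then use the inequality $n^{-2}\sum|x_i-x_j|^2\le(1-\lambda_2)^{-1}n^{-1}\sum w_{ij}|x_i-x_j|^2$ for the vectors $x_i=P_{A_i}$, and let $\eps\to0$.
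\end{proof}

The field matters. On $\mathbb F_2^{m\times m}$, the walk that adds $uv^\top$, for uniform $u$ and $v$, has eigenvalues $2^{-j}$ for $j=0,\dots,m$, and the eigenvalue $1$ is simple. Its steps have rank at most one, whereas a random difference has expected rank $\Omega(m)$.

\section{Noisy version}

\subsection{The embedding}

Again let $N=2t$. For a real $t\times t$ matrix $A$ and an invertible $N\times N$ matrix $T$, put
\[
 C_A=\begin{pmatrix}I&0\\A&I\end{pmatrix},\qquad Z_A=TC_A,\qquad F_A=I-(I+Z_AZ_A^\top)^{-1}.
\]
Note that $C_AC_B=C_{A+B}$ and $0\preceq F_A\preceq I$. The embedding is $A\mapsto F_A$, where $T$ is chosen so that the average of $F_A$ is close to $I/2$. Write
\[
 \omega(A)=\nF{F_A-I/2}^2=\frac14\sum_i\Bigl(\frac{\sigma_i(Z_A)^2-1}{\sigma_i(Z_A)^2+1}\Bigr)^2 .
\]

\subsection{Analysis}

\begin{lemma}\label{lem:lip}
For all $T$, $A$ and $Q$, we have $\nF{F_A-F_Q}^2\le3\psi(A-Q)$.
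\end{lemma}

\begin{proof}
Write $A-Q=E+D$, attaining the minimum in \eqref{eq:psi}. The matrix $Z_A-Z_{Q+D}$ has rank at most $\rank E$. So $F_A-F_{Q+D}$ has rank at most $2\rank E$. Its norm is at most $1$, and hence $\nF{F_A-F_{Q+D}}\le\sqrt{2\rank E}$.

Next, let $Z=Z_{Q+xD}$ for $x\in[0,1]$, and let $\hat D=C_D-I$. Then $dZ/dx=Z\hat D$. Putting $R=(I+ZZ^\top)^{-1}Z$, we get
\[
 \frac{d}{dx}F_{Q+xD}=R(\hat D+\hat D^\top)R^\top .
\]
Since $\|R\|\le1/2$, it follows that $\nF{F_{Q+D}-F_Q}\le\nF D/\sqrt8$. The triangle and Cauchy--Schwarz inequalities now give the bound, with the constant $2+1/8$.
\end{proof}

\begin{lemma}\label{lem:omega}
For all $T$, $A$ and $Q$, we have $\psi(A-Q)\le240(\omega(A)+\omega(Q))$.
\end{lemma}

\begin{proof}
For $\sigma>0$,
\[
 \min((\sigma-1)^2,1)\le\frac{25}9\Bigl(\frac{\sigma^2-1}{\sigma^2+1}\Bigr)^2 .
\]
Indeed, $(\sigma+1)/(\sigma^2+1)\ge3/5$ on $(0,2]$, and $(\sigma^2-1)/(\sigma^2+1)\ge3/5$ on $[2,\infty)$. The right side is unchanged by $\sigma\mapsto1/\sigma$. So if $O_1$ and $O_2$ are the orthogonal polar factors of $Z_Q^{-1}$ and $Z_A$, then $\psi(Z_Q^{-1}-O_1)\le12\omega(Q)$ and $\psi(Z_A-O_2)\le12\omega(A)$.

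Using \eqref{eq:psi}, write $Z_Q^{-1}=O_1+E_1+D_1$ and $Z_A=O_2+E_2+D_2$ optimally, with $\|D_1\|,\|D_2\|\le1$. Multiplying these,
\[
 C_{A-Q}=Z_Q^{-1}Z_A=O_1O_2+E+D,
\]
where $E=E_1Z_A+(O_1+D_1)E_2$ and $D=D_1(O_2+D_2)+O_1D_2$. We have $\rank E\le\rank E_1+\rank E_2$ and $\nF D^2\le5(\nF{D_1}^2+\nF{D_2}^2)$. Therefore $\psi(C_{A-Q}-O_1O_2)\le60(\omega(A)+\omega(Q))$.

In singular bases of $A-Q$, the matrix $C_{A-Q}$ splits into blocks $\left(\begin{smallmatrix}1&0\\\sigma&1\end{smallmatrix}\right)$, one for each singular value $\sigma$. Such a block has norm $\sigma/2+\sqrt{1+\sigma^2/4}\ge1+\sigma/2$. Together with Weyl's inequality, this gives, for $i\le t$,
\[
 1+\sigma_i(A-Q)/2\le\sigma_i(C_{A-Q})\le1+\sigma_i(C_{A-Q}-O_1O_2).
\]
Thus $\psi(A-Q)\le4\psi(C_{A-Q}-O_1O_2)$.
\end{proof}

\begin{lemma}\label{lem:noisyembed}
Let $\mu$ be a finitely supported distribution on $t\times t$ matrices of norm at most $H\ge2$. In time $|\supp\mu|\cdot\poly(t,\log H)$ one can compute $T$ such that, for every real $t\times t$ matrix $Q$,
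\[
 \E_{A\sim\mu}\psi(A-Q)\le240\E_{A\sim\mu}\nF{F_A-F_Q}^2+1 .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:scale} with $\Psi(G)=2\E_A\ln\det(I+C_A^\top GC_A)$ and $\zeta=1/(120\sqrt N)$. Here $Y(T)=2\E_AF_A$, which lies between $0$ and $2I$. Since $\det C_A=1$,
\[
 \Phi(T^\top T)=\E_A\sum_i\ln\frac{(1+\sigma_i(Z_A)^2)^2}{\sigma_i(Z_A)^2}\ge0 .
\]
Also $\Phi(I)=O(N\log H)$, which gives the running time.

The resulting $T$ satisfies $\nF{\E_AF_A-I/2}\le\zeta/2$. Moreover, $\nF{F_Q-I/2}\le\sqrt N/2$ for every $Q$. Expanding the square around $I/2$,
\[
 \E_A\nF{F_A-F_Q}^2\ge\E_A\omega(A)+\omega(Q)-\zeta\sqrt N/2 .
\]
Now apply Lemma~\ref{lem:omega}.
\end{proof}

To keep $\Lambda$ bounded, we use a two-sided Gaussian sketch, as in \cite{AN13}.

\begin{lemma}\label{lem:sketch}
Let $S$ have $t$ rows and independent $N(0,1/t)$ entries. If $1\le x\le\min(t,\psi(\Delta))$, then $\psi(S\Delta)\ge x/18$ with probability at least $1-2e^{-t/16}$.
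\end{lemma}

\begin{proof}
By shrinking singular values, we get $\Delta'=\Delta X$ with $\|X\|\le1$, $\|\Delta'\|\le1$ and $\nF{\Delta'}^2=x$. Then $\psi(S\Delta)\ge\psi(S\Delta')$.

The Chevet--Gordon bound \cite[Proposition~10.1]{HMT11} gives $\E\|S\Delta'\|\le\|\Delta'\|+\nF{\Delta'}/\sqrt t\le2$. By Gaussian concentration, $\|S\Delta'\|\le3$ except with probability $e^{-t/2}$.

Next, $\nF{S\Delta'}^2$ is distributed as $\sum_ja_jg_j^2$, for independent standard Gaussians $g_j$ and weights $a_j\ge0$ with $\sum_ja_j=x$ and $\sum_ja_j^2\le x/t$. Such a sum is at most $x-2(y\sum_ja_j^2)^{1/2}$ with probability at most $e^{-y}$ \cite[Lemma~1]{LM00}. Taking $y=t/16$, we get $\nF{S\Delta'}^2\ge x/2$ except with probability $e^{-t/16}$. When both events hold, $\psi(S\Delta')\ge\nF{S\Delta'}^2/9\ge x/18$.
\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:noisy}
Let $\delta\in(0,1)$ be a constant, and let $1\le k\le m$. A set $\PS$ of $n$ matrices can be preprocessed in time and space $\tO(n^{1+\delta})$, with the following guarantee. Given a query $Q$, in time $\tO(n^\delta)$ and with probability at least $2/3$, the data structure returns $A\in\PS$ with
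\[
 \tail_{\alpha k}(A-Q)\le2\sqrt\alpha\cdot\min_{A'\in\PS}\tail_k(A'-Q),
\]
where $\alpha=O(1/\delta)$ is an integer depending only on $\delta$.
\end{theorem}

\begin{proof}
First fix $r>0$, and suppose that $\tail_k(A^*-Q)\le r$ for some $A^*\in\PS$. Call $A$ acceptable if $\tail_{\alpha k}(A-Q)\le\sqrt\alpha\,r$, where $\alpha\ge18$ is chosen below. Let
\[
 u=\lceil64\ln n\rceil,\qquad k'=ku,\qquad t=\alpha k',\qquad \tilde A=(\sqrt k/r)\,A\otimes I_u .
\]
By the observations after \eqref{eq:psi}, $\psi(\tilde A^*-\tilde Q)\le2k'$, and $\psi(\tilde A-\tilde Q)>t$ for every unacceptable $A$.

Let $\hat A=S\tilde AS'^\top$, for independent $t\times mu$ matrices $S,S'$ as in Lemma~\ref{lem:sketch}. The sketch does not increase rank, and it preserves squared Frobenius norms in expectation. By \eqref{eq:psi} and Markov's inequality, $\psi(\hat A^*-\hat Q)\le20k'$ with probability at least $0.9$.

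Apply Lemma~\ref{lem:sketch} on each side, and take a union bound. With probability at least $0.99$, every unacceptable $A$ has $\psi(\hat A-\hat Q)\ge t/324$. Also with probability at least $0.99$, the norms of $S$ and $S'$ are at most $\poly(mu)$; we give up otherwise. Assume all three events.

Let $f_\mu(A)=F_{\hat A}/\sqrt{60k'}$, where $T$ is given by Lemma~\ref{lem:noisyembed} for the sketched distribution. Then $|f_\mu|^2\le\alpha/30$. Condition (i) of Definition~\ref{def:scheme} follows from Lemma~\ref{lem:lip}. With $\gamma=1/2$, the average squared distance in condition (ii) is at least
\[
 \frac{t/648-1}{240\cdot60k'}\ge\frac{\alpha/648-1}{14400}.
\]
This is at least $a=2/\delta$ for a suitable $\alpha=O(1/\delta)$. Theorem~\ref{thm:hash}, applied with $\delta/2$, gives the exponent $\delta$. The overall success probability is at least $0.88\cdot0.9>2/3$.

It remains to remove the knowledge of $r$. The possible inputs form an $H$-discrete family with $\log H=\poly(m,b)$. So every nonzero tail of a difference lies in $[1/H,\,2\sqrt mH]$. Build the above structure for each power of two $r$ in $[1/(4H\sqrt\alpha),\,4\sqrt mH]$, and answer with the smallest $r$ that succeeds. If the optimum is positive, one of these values lies between it and its double. If the optimum is zero, the smallest $r$ yields a tail less than $1/H$, which is zero.
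\end{proof}

\section{Lower bounds}

\subsection{Factors below two}

We use the following standard consequence of randomized SETH \cite{IPZ01,Wil05}. For every $\eps>0$ there is a constant $C$ such that no randomized $O(n^{2-\eps})$-time algorithm decides, given two sets of $n$ vectors in $\{0,1\}^{C\log n}$, whether some vector of the first set is orthogonal to some vector of the second.

The gadget is the classical matrix factorization of a quadratic form by a Clifford algebra.

\begin{lemma}\label{lem:clifford}
Let $m=2^e$. There are linear maps $X\mapsto A(X)$ and $Y\mapsto Q(Y)$ from $\R^e$ to $m\times m$ matrices, whose entries are zeros or signed coordinates, with the following property. The rank of $A(X)-Q(Y)$ is $m$ if $\ip XY\ne0$, and is at most $m/2$ if $\ip XY=0$.
\end{lemma}

\begin{proof}
On the exterior algebra of $\R^e$, let $A(X)$ be the wedge product with $X$, and let $-Q(Y)$ be contraction with $Y$. Both square to zero, and their anticommutator is $\ip XYI$. So $(A(X)-Q(Y))^2=\ip XYI$. If $\ip XY\ne0$, the difference is invertible. Otherwise its image lies in its kernel.
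\end{proof}

\begin{theorem}\label{thm:seth}
Assume randomized SETH, and fix constants $1\le c<2$, $a\ge1$ and $\eps\in(0,1)$. No data structure for $c$-approximate nearest neighbor under the rank distance has preprocessing time $O((nmb)^a)$ and query time $O(n^{1-\eps}(mb)^a)$. The same holds for finding $A$ with $\tail_{\lfloor ck\rfloor}(A-Q)\le c'\min_{A'}\tail_k(A'-Q)$, for any finite $c'$.
\end{theorem}

\begin{proof}
Consider an orthogonal vectors instance of dimension $d=C\log n$. We first shorten the vectors by packing coordinates into integers, an idea from \cite{Wil18}. Pad with zeros, and split the coordinates into blocks of size $l=\lceil\sqrt{\log n}\rceil$. Let $z=d+1$. Encode block $j$ of a vector $x$ of the first set, and of a vector $y$ of the second, as
\[
 X_j=\sum_{i=0}^{l-1}x_{j,i}z^i,\qquad Y_j=\sum_{i=0}^{l-1}y_{j,i}z^{l-1-i}.
\]
Computing $\sum_jX_jY_j$ in base $z$ involves no carries, and the digit at $z^{l-1}$ is $\ip xy$. So $\ip xy=0$ if and only if $\ip{(X,1)}{(Y,-v)}=0$ for some integer $0\le v<z^{2l-1}$ whose digit at $z^{l-1}$ is zero. There are $n^{o(1)}$ such values of $v$.

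The new vectors have dimension $e=O(C\sqrt{\log n})$. Lemma~\ref{lem:clifford} turns them into $n$ points and $n^{1+o(1)}$ queries, with $m=n^{o(1)}$ and $b=O(\log n)$. If there is no orthogonal pair, all distances equal $m$. Otherwise some distance is at most $k=m/2$. Since $ck<m$, either kind of data structure then returns a point at distance less than $m$, which we can verify.

Split the points into groups of size $n^{1/(2a)}$, preprocess each group, and ask every query in every group. The total time is $n^{3/2+o(1)}+n^{2-\eps/(2a)+o(1)}$. The saving in the exponent does not depend on $C$, a contradiction.
\end{proof}

\subsection{Data-independent hashing}

A random map chosen independently of the data, followed by ordinary LSH, is a data-independent hash family. Coordinate sampling is of this kind. The next theorem shows that no such family works for the rank distance on all integer matrices, even with the largest possible gap. The proof uses the averaging argument of \cite{AMM85}.

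\begin{theorem}\label{thm:oblivious}
Let $h$ be a random function on $\Z^{m\times m}$. Suppose that $\Pr[h(A)=h(B)]$ is at least $p_1$ whenever $\rank(A-B)\le k$, and at most $p_2$ whenever $\rank(A-B)=m$. Then $p_1\le p_2+2^{-k}$.
\end{theorem}

\begin{proof}
Collision probabilities form a positive semidefinite kernel. Average $\Pr[h(A)=h(A+\Delta)]$ over $A$, using a translation-invariant mean on $\Z^{m\times m}$. The result is a positive definite function of $\Delta$, equal to $1$ at zero. By Bochner's theorem it equals $\int\chi(\Delta)\,d\pi(\chi)$, for a probability measure $\pi$ on the characters of $\Z^{m\times m}$. It is at least $p_1$ when $\rank\Delta\le k$, and at most $p_2$ when $\rank\Delta=m$.

Let $\Delta$ have independent uniform entries in $\{-R,\dots,R\}$. As $R\to\infty$, it has full rank with probability tending to one, and $\E\chi(\Delta)\to0$ for each $\chi\ne1$. Hence $\pi(\{1\})\le p_2$.

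Now let $\Delta=\sum_{i=1}^ku_iv_i^\top$, where the $u_i$ are uniform in $\{-R,\dots,R\}^m$ and the $v_i$ are uniform in $\{-R',\dots,R'\}^m$, all independent. As $R'\to\infty$, we have $\E\chi(u_iv_i^\top)\to\Pr[u_i\in G_\chi]$, where $G_\chi$ is the subgroup of those $u$ with $\chi(uv^\top)=1$ for all $v\in\Z^m$.

If $\chi\ne1$, then $G_\chi$ misses some unit vector $e_j$, and so never contains both $u$ and $u+e_j$. Thus $\Pr[u_i\in G_\chi]\le(R+1)/(2R+1)$. By dominated convergence, $p_1\le\pi(\{1\})+((R+1)/(2R+1))^k$. Let $R\to\infty$.
\end{proof}

For $k\ge2\log_2n$, a family with $p_1\ge1/n$ therefore has $p_2\ge(1-1/n)p_1$, which is of no use for search.

\section{Conclusions}

Coordinate sampling can be replaced by a change of inner product that adapts to the data. This handles corruption in unknown directions, and without noise it attains the optimal approximation threshold.

With noise we obtain only constant factors, and we do not know whether discarding $(2+\eps)k$ singular values suffices. The case $c=2$ and the best exponent for $c>2$ also remain open. The constants hidden in our running times are exponential in $\poly(1/\delta)$, so sampling remains preferable for diagonal matrices. Finally, it would be interesting to allow sparse and low-rank corruption together, with separate budgets, as in robust PCA \cite{CLMW11}.

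\begin{thebibliography}{CLMW11}\small
\setlength{\itemsep}{0pt}
\bibitem[AMM85]{AMM85} I. Aharoni, B. Maurey, B. Mityagin. Uniform embeddings of metric spaces and of Banach spaces into Hilbert spaces. \emph{Israel J. Math.}, 1985.
\bibitem[AMR05]{AMR05} C. Auderset, C. Mazza, E. Ruh. Angular Gaussian and Cauchy estimation. \emph{J. Multivariate Anal.}, 2005.
\bibitem[AN13]{AN13} A. Andoni, H. Nguyen. Eigenvalues of a matrix in the streaming model. \emph{SODA}, 2013.
\bibitem[AN25]{AN25} A. Andoni, N. Shekel Nosatzki. Embeddings into similarity measures for nearest neighbor search. \emph{FOCS}, 2025.
\bibitem[ANN$^+$17]{ANN17} A. Andoni, H. Nguyen, A. Nikolov, I. Razenshteyn, E. Waingarten. Approximate near neighbors for general symmetric norms. \emph{STOC}, 2017.
\bibitem[ANN$^+$18]{ANN18} A. Andoni, A. Naor, A. Nikolov, I. Razenshteyn, E. Waingarten. Data-dependent hashing via nonlinear spectral gaps. \emph{STOC}, 2018.
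\bibitem[AR15]{AR15} A. Andoni, I. Razenshteyn. Optimal data-dependent hashing for approximate near neighbors. \emph{STOC}, 2015.
\bibitem[AR16]{AR16} A. Andoni, I. Razenshteyn. Tight lower bounds for data-dependent locality-sensitive hashing. \emph{SoCG}, 2016.
\bibitem[BDGL16]{BDGL16} A. Becker, L. Ducas, N. Gama, T. Laarhoven. New directions in nearest neighbor searching with applications to lattice sieving. \emph{SODA}, 2016.
\bibitem[CLMW11]{CLMW11} E. Cand\`es, X. Li, Y. Ma, J. Wright. Robust principal component analysis? \emph{J. ACM}, 2011.
\bibitem[Eld13]{Eld13} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.}, 2013.
\bibitem[For02]{For02} J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. Syst. Sci.}, 2002.
\bibitem[GGOW18]{GGOW18} A. Garg, L. Gurvits, R. Oliveira, A. Wigderson. Algorithmic and optimization aspects of Brascamp--Lieb inequalities, via operator scaling. \emph{Geom. Funct. Anal.}, 2018.
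\bibitem[HM17]{HM17} S. Har-Peled, S. Mahabadi. Proximity in the age of distraction: Robust approximate nearest neighbor search. \emph{SODA}, 2017. arXiv:1511.07357.
\bibitem[HMT11]{HMT11} N. Halko, P.-G. Martinsson, J. Tropp. Finding structure with randomness. \emph{SIAM Review}, 2011.
\bibitem[HS24]{HS24} H. Hirai, K. Sakabe. Gradient descent for unbounded convex functions on Hadamard manifolds and its applications to scaling problems. arXiv:2404.09746, 2024.
\bibitem[IM98]{IM98} P. Indyk, R. Motwani. Approximate nearest neighbors: Towards removing the curse of dimensionality. \emph{STOC}, 1998.
\bibitem[IPZ01]{IPZ01} R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? \emph{J. Comput. Syst. Sci.}, 2001.
\bibitem[JWZ24]{JWZ24} R. Jayaram, E. Waingarten, T. Zhang. Data-dependent LSH for the earth mover's distance. \emph{STOC}, 2024.
\bibitem[KNT21]{KNT21} D. Kush, A. Nikolov, H. Tang. Near neighbor search via efficient average distortion embeddings. \emph{SoCG}, 2021.
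\bibitem[KT02]{KT02} J. Kleinberg, \'E. Tardos. Approximation algorithms for classification problems with pairwise relationships. \emph{J. ACM}, 2002.
\bibitem[LM00]{LM00} B. Laurent, P. Massart. Adaptive estimation of a quadratic functional by model selection. \emph{Ann. Statist.}, 2000.
\bibitem[LZ08]{LZ08} A. Lubotzky, E. Zelmanov. Dimension expanders. \emph{J. Algebra}, 2008.
\bibitem[Nao21]{Nao21} A. Naor. An average John theorem. \emph{Geom. Topol.}, 2021.
\bibitem[Rub18]{Rub18} A. Rubinstein. Hardness of approximate nearest neighbor search. \emph{STOC}, 2018.
\bibitem[Sra16]{Sra16} S. Sra. Positive definite matrices and the S-divergence. \emph{Proc. Amer. Math. Soc.}, 2016.
\bibitem[Tyl87]{Tyl87} D. Tyler. A distribution-free M-estimator of multivariate scatter. \emph{Ann. Statist.}, 1987.
\bibitem[Wil05]{Wil05} R. Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theoret. Comput. Sci.}, 2005.
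\bibitem[Wil18]{Wil18} R. Williams. On the difference between closest, furthest, and orthogonal pairs. \emph{SODA}, 2018.
\end{thebibliography}

\appendix
\section{Trading space for query time}\label{app}

With more space, the query can follow a single path, and the witnesses alone suffice to answer it.

\subsection{A single long filter}

\begin{lemma}\label{lem:long}
Given a scheme with constants $1<a\le2$, $\Lambda$ and $\gamma$, and with cost $C_f$, one can preprocess $\PS$ in time $C_f\,n^{O(\Lambda/(a-1)^2)}$. A query takes time $C_f(\log n)^{O(\Lambda)}$ and returns an acceptable point or fails. If the scheme serves the query, it succeeds with probability at least $0.9$.
\end{lemma}

\begin{proof}
Assume that $n\ge100$, and put
\[
 \beta=\xi=\frac{a-1}{4a},\qquad\tau_1=\frac{1600\,a\ln(100n)}{(a-1)^2},\qquad
 \tau_0=\ln\tau_1,\qquad L=\lceil\tau_1/\tau_0\rceil .
\]
Let $\Theta=100Le^{\Lambda\tau_0}$. Build a complete tree of depth $L$ and degree $\lceil2\Theta\ln(100L)\rceil=e^{O(\Lambda\tau_0)}$. It has $e^{O(\Lambda\tau_1)}$ nodes.

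The root has weights $w\equiv1$. Each edge out of a node with weights $w$ carries an independent filter for $w$, of length $\tau_0$ and with $\lceil\Lambda\tau_0/\xi\rceil$ steps. It also carries a threshold $U$, uniform in $[0,\Theta]$. The child receives the weights $w\ell^\beta$. The query takes the first edge with $\ell(q)\ge U$, and tests the witnesses on that edge. The time bounds follow.

The filters along a path concatenate to one filter of length $\tau=L\tau_0\ge\tau_1$. Let $\Pr_q$ be the law of such a long filter, reweighted by the density $\ell(q)$. By Lemma~\ref{lem:filter}(a), at each node the query finds no edge with probability at most $1/(100L)$. If it finds one, the selected filter has density proportional to $\min(\ell(q),\Theta)$. This is within total variation distance $1/(100L)$ of the density $\ell(q)$. So the law of the filter along the path of $q$ is within distance $0.02$ of $\Pr_q$.

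Let $Z=\sum_{x\in\PS}(\ell(x)/\ell(q))^\beta$. Since $(1-\xi)(1-\beta)a\ge(a+1)/2$, Lemma~\ref{lem:filter}(c) gives $\E_q[\one_{\mathcal B}Z]\le ne^{-\beta(a+1)\tau/4}$.

Under $\Pr_q$, the vectors $\bar g_i=g_i-\eta f_i(q)$ are independent standard Gaussians. With $v_i=f_i(x^*)-f_i(q)$, we have $|v_i|\le1$ and
\[
 \ln\frac{\ell(x^*)}{\ell(q)}=\sum_i\bigl(\eta\ip{\bar g_i}{v_i}-\eta^2|v_i|^2/2\bigr).
\]
By Chebyshev's inequality, $Z\ge e^{-\beta(\tau/2+5\sqrt\tau)}$ with probability at least $0.96$. Markov's inequality now yields
\[
 \Pr\nolimits_q[\mathcal B]\le0.04+ne^{-\beta(a-1)\tau/4+5\beta\sqrt\tau}\le0.04+ne^{-\beta(a-1)\tau/8}\le0.05 .
\]
If the long filter is not blind, one of its witnesses is acceptable except with probability $1/n$. The total failure probability is at most $0.02+0.05+0.01$.
\end{proof}

\begin{corollary}
For every constant $\eps\in(0,1]$, there is a $(2+\eps)$-approximate nearest neighbor data structure for the rank distance, with $\tO(n^{O(1/\eps^2)})$ preprocessing time and space, query time $\poly(m,b,\log n)$, and success probability at least $2/3$.
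\end{corollary}

\begin{proof}
Follow the proof of Theorem~\ref{thm:rank} with $c=2+\eps$ and $\gamma=\eps/8$. Then $\Lambda\le2$, and by \eqref{eq:a} we may take $a=1+\eps/4$. Use Lemma~\ref{lem:long} in place of Theorem~\ref{thm:hash}.
\end{proof}

\end{document}
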